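\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\G{{\mathcal G}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\sN{{\mathsf N}}
\def\p{{\partial}}
\def\xL{{\rm L}}
\def\xH{{\rm H}}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}

\title[Limit law of the blow-up time]{Limit law of the blow-up time for the
critical nonlinear Schr\"odinger equation with small multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The law of the blow-up time of the focusing mass-critical nonlinear
Schr\"odinger equation with a real multiplicative noise is determined in the
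limit of small intensity $\epsilon$. The initial data are close to the ground
state and their mass is within $O(\epsilon^{2/3})$ of the critical mass. In
this window noise and self-focusing have equal strength. On the time scale
$\epsilon^{-1/3}$ the center, the width and the mass of the soliton converge to
a finite dimensional diffusion: the width obeys a singular Langevin equation and
mass is lost to radiation. The rescaled blow-up time converges to the time at
which the width vanishes, and the blow-up point converges as well. It follows
that a weak noise hastens the collapse, or delays it, by any prescribed factor
with probabilities that do not vanish with $\epsilon$. The results are
unconditional in dimension one. In dimension two they rely on the spectral
property of Merle and Rapha\"el.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}
This article deals with the focusing nonlinear Schr\"odinger (NLS) equation with
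critical power in a weak random potential,
\begin{equation}\label{e1}
i\,du+\left(\Delta u+|u|^{4/d}u\right)dt=\sqrt{\epsilon}\,u\circ dW,
\qquad x\in\R^d,\quad d=1,2.
\end{equation}
The Wiener process $W$ is real valued and correlated in space, and $\circ$ is
the Stratonovich product. For $d=2$ the equation describes the self-focusing of
a laser beam in a random medium, and excitons in a molecular monolayer subject
to thermal fluctuations, see \cite{BCIRG,FP}.

Without noise, the mass and the energy
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac{d}{2d+4}\int|u|^{2+4/d}$$
are conserved. Let $Q$ be the positive radial solution of$\Delta Q-Q+Q^{1+4/d}=0$ in $\xH^1$. Solutions with $M(u)<M(Q)$ are global
\cite{W83}, whereas the solution issued from $(1+\delta)Q$ blows up for every
$\delta>0$. Blow-up near $Q$ was analysed by Merle and Rapha\"el
\cite{MR1,MR2,Ra}. The noise in \eqref{e1} preserves the mass but not the
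energy. A basic question is what it does to the blow-up time $\T$.

Simulations show that the collapse becomes a random event, which the noise often
delays or suppresses \cite{BSDDM,DDM,MRRY}. The rigorous results are statements
of positivity or one-sided bounds. Blow-up with positive probability is proved
by de Bouard and Debussche \cite{dBD05} and by Millet and Roudenko \cite{MiR},
and special blow-up solutions are constructed in \cite{FSZ,SZ}. Gautier \cite{G}
proved a uniform large deviation principle. For fixed data and fixed $T$ he
deduced an exponential upper bound on the probability of an early blow-up and,
under a condition on the noise, an exponential lower bound on that of a late
one. A bound for short times is given in \cite{FW}. Noise that does not preserve
the mass acts by a different mechanism, see \cite{BRZ}. To our knowledge, no
non-degenerate limit law for $\T$ has been obtained in any regime.

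We obtain such a law in the regime where a small noise has an effect of order
one. The width of the soliton is a neutral direction of the critical equation.
In a time $t$, an excess of mass $\delta$ changes the width by $\delta t^2$, the
random force changes it by $\sqrt\epsilon\,t^{3/2}$, and the radiation excited
by the noise removes a mass $\epsilon t$. The three effects balance when
$$t\sim\epsilon^{-1/3},\qquad \delta\sim\epsilon^{2/3}.$$
We prove that on these scales the width $\ell$ and the excess mass $m$ of the
core satisfy in the limit
$$\ddot\ell=-\frac{4}{\|yQ\|_{\xL^2}^2}\,\frac{m}{\ell^3}+\text{white noise},
\qquad \dot m=-\Gamma,$$
where $\Gamma>0$ is computed from the linearized equation. We also prove that
$\epsilon^{1/3}\T$ converges to the time at which $\ell$ vanishes. Blow-up is
thus decided by a race: it occurs on this scale if and only if the core
collapses before it has radiated its excess mass. The data are general $\xH^1$
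perturbations of $Q$, with no symmetry, no finite variance and no sign condition
on the energy.

Without noise, the equation for $\ell$ is the adiabatic law of Malkin \cite{Ma}
and of Fibich and Papanicolaou \cite{FP}. Randomly forced equations for the
width are derived formally in \cite{BCIRG,FP}. Rigorous stochastic modulation
equations are known for stable solitons, see for instance \cite{dBD09,HZ} for
the Korteweg--de Vries equation. Here the soliton is unstable, the radiation
enters at leading order, and the limit has to be connected with a true
singularity.

The proof has three parts. First, the radiated mass is measured by a quadratic
form which is exactly conserved by the linearized flow; physically it is the
number of Bogoliubov quasi-particles. Thanks to this exact conservation, local
decay of the radiation in time average, with no rate, suffices to close the
system. Second, we give a blow-up criterion that survives the noise and allows
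positive energy. It is based on the local virial inequality and the monotonicity
of $b/\lambda$, both of which are ideas of \cite{MR1,MR2,Ra}. Third, we exclude
a tie in the race. This uses hypoellipticity and a volume argument in the spirit
of Saari's work on collisions \cite{Sa}.

Section \ref{s2} fixes the notations and states the limit theorem. The tools are
gathered in Section \ref{s3} and the theorem is proved in Section \ref{s4}.
Section \ref{s5} draws the consequences for the probability of blow-up.

\section{Notations and preliminaries}\label{s2}
\subsection{Notations}
Spaces of complex valued functions are regarded as real vector spaces, with
$(u,v)=\Re\int u\overline v$ and $\|u\|^2=(u,u)$. We write $u=u_1+iu_2$,
$f(u)=|u|^{4/d}u$, $E_+=\max(E,0)$ and
$$\Lambda=\tfrac d2+y\cdot\nabla,\qquad M_Q=M(Q),\qquad \kappa=\|yQ\|^2.$$
The ground state and its derivatives are $O(e^{-|y|})$. For
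$g=(X,\lambda,\gamma)\in\R^d\times(0,\infty)\times\R/2\pi\mathbb Z$ we set
$gv=\lambda^{-d/2}e^{i\gamma}v((\cdot-X)/\lambda)$. We use the local norms
$$|\eta|_0^2=\int|\eta|^2e^{-|y|/2}dy,\qquad |\eta|_1^2=|\eta|_0^2+\|\nabla\eta\|^2.$$
By the Poincar\'e inequality for exponential weights, replacing $e^{-|y|/2}$ by
$e^{-c|y|}$ with $c>0$ changes $|\cdot|_1$ into an equivalent norm. We shall
also use that a continuous local martingale $n$ starting from $0$ satisfies
\begin{equation}\label{emart}
\PP\left(\exists t:\ n_t\geq a\langle n\rangle_t+r\right)\leq e^{-2ar},\qquad a,r>0.
\end{equation}

\subsection{Properties of the linearized group}\label{s22}
Let $V_-=Q^{4/d}$, $V_+=(1+\frac4d)V_-$, $L_\pm=-\Delta+1-V_\pm$ and
$L\eta=L_+\eta_1+iL_-\eta_2$. The linearized equation is $\p_s\eta=\A\eta$ with
$\A=-iL$. The following facts are in \cite{W85}, see also \cite{Kw}. There is a
radial Schwartz function $\rho$ with $L_+\rho=|y|^2Q$, and
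\begin{equation}\label{ealg}
\begin{gathered}
L_-Q=0,\qquad L_+\Lambda Q=-2Q,\qquad L_-(|y|^2Q)=-4\Lambda Q,\\
L_+\nabla Q=0,\qquad L_-(yQ)=-2\nabla Q.
\end{gathered}
\end{equation}
The operator $L_-$ is nonnegative and its kernel is spanned by $Q$. The form
$(L_+\cdot,\cdot)$ is coercive in $\xH^1$ on the orthogonal complement of $Q$,
$|y|^2Q$ and the $y_jQ$. The space
$$\G={\rm span}\{iQ,\ \Lambda Q,\ i|y|^2Q,\ \rho,\ \p_jQ,\ iy_jQ\}$$
is invariant under $\A$ and $\xL^2=\G\oplus(i\G)^\perp$. The projection $P$ on
the second summand commutes with $\A$. On $P\xH^1$ the form $(L\cdot,\cdot)$ is
an inner product equivalent to that of $\xH^1$, for which $\A$ is skew-adjoint.
With $|\A|=(-\A^2)^{1/2}$ on this space, we define the \emph{radiated mass}
\begin{equation}\label{eN}
N(w)=\left(L|\A|^{-1}Pw,Pw\right).
\end{equation}
Lemma \ref{l1} shows that it is well defined. By Lemmas \ref{l1} and \ref{l3} it
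is the long time average of $\|e^{s\A}Pw\|^2$.

The virial form of Merle and Rapha\"el is
$$H(\eta)=\|\nabla\eta\|^2+\frac12\int\left(\eta_1^2\,y\cdot\nabla V_+
+\eta_2^2\,y\cdot\nabla V_-\right)=\frac12([L,\Lambda]\eta,\eta).$$
Their spectral property is the following statement.
\begin{itemize}
\item[(S)] There is $c>0$ such that $H(\eta)\geq c|\eta|_1^2$ for every
$\eta\in\xH^1$ orthogonal to $Q$, $\Lambda Q$, $y_jQ$, $i\Lambda Q$,
$i\Lambda^2Q$ and $i\p_jQ$, $1\le j\le d$.
\end{itemize}
For $d=1$ this is a theorem of \cite{MR1}. For $d=2$ it has a numerically
assisted proof \cite{FMR}, and we assume it throughout.

\subsection{The noise and the solutions}
We write $W=\sum_ke_k\beta_k$, with independent Brownian motions $\beta_k$ and
real $C^1$ functions $e_k$, and we make two assumptions.
\begin{itemize}
\item[(A)] $\sup_x\sum_k\left(e_k(x)^2+|\nabla e_k(x)|^2\right)<\infty$.
\item[(B)] A continuous, exponentially decaying real function orthogonal to all
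the $e_k$ is zero.
\end{itemize}
Let $W_c$ be a cylindrical Wiener process. Both assumptions hold for
$W=\Phi W_c$ when $\Phi$ is Hilbert--Schmidt from $\xL^2$ into $\xH^s$,
$s>1+d/2$, and $\ker\Phi^*=\{0\}$. They also hold for the homogeneous noise
$W=\phi*W_c$ with $0\neq\phi\in\xH^1$, because an exponentially decaying
function has an analytic Fourier transform.

Under (A) the map $u\mapsto(e_ku)_k$ is bounded from $\xH^1$ into $l^2(\xH^1)$.
The local theory of \cite{dBD03} therefore applies, with the stochastic
Strichartz estimates of \cite{BM,Hn} when $d=2$. There is a unique maximal
solution, continuous on $[0,\T)$ with values in $\xH^1$, and unbounded in
$\xH^1$ if $\T<\infty$. Its mass is constant and, with
$j=\Im(\overline u\nabla u)$,
\begin{equation}\label{eE}
dE=\frac\epsilon2\sum_k\Big(\int|\nabla e_k|^2|u|^2\Big)dt
-\sqrt\epsilon\sum_k\Big(\int j\cdot\nabla e_k\Big)d\beta_k.
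\end{equation}

\subsection{The limit theorem}
From now on $h=\epsilon^{1/3}$, and $\tau=ht$ is the slow time. We fix
independent Brownian motions $B_k$ and take $\beta_k(t)=h^{-1/2}B_k(ht)$. This
does not change the law of the solution, and
\begin{equation}\label{escal}
\sqrt\epsilon\,d\beta_k=h\,dB_k,\qquad\epsilon\,dt=h^2d\tau.
\end{equation}
For $q\in\R^d$ and $\ell>0$ let
$$U_k(q,\ell)=\int e_k(q+\ell y)Q(y)^2dy,\qquad
\Gamma(q,\ell)=\sum_kN\big(i\,e_k(q+\ell\,\cdot)Q\big).$$
The limit process $Z=(q,\ell,\dot q,\dot\ell,m)$ solves $dq=\dot q\,d\tau$,
$d\ell=\dot\ell\,d\tau$ and
\begin{equation}\label{elim}
\left\{\begin{aligned}
d\dot q&=-\frac2{M_Q}\sum_k\nabla_qU_k(q,\ell)\,dB_k,\\
d\dot\ell&=-\frac{4m}{\kappa\ell^3}\,d\tau-\frac2\kappa\sum_k\p_\ell U_k(q,\ell)\,dB_k,\\
dm&=-\Gamma(q,\ell)\,d\tau.
\end{aligned}\right.
\end{equation}
Its lifetime in $\{\ell>0\}$ is denoted by $\tau_*\in(0,\infty]$. We shall see
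that $\ell$ tends to $0$ and $q$ has a limit at $\tau_*$ when $\tau_*$ is
finite.

\begin{thrm}\label{t1}
Let $d=1$, or let $d=2$ and {\rm(S)} hold. Assume {\rm(A)} and {\rm(B)}. Let
$u^\epsilon$ be the solution of \eqref{e1} with initial datum $Q+hw^\epsilon$,
where, as $\epsilon\to0$,
$$w^\epsilon\to w\ \text{ in }\xH^1,\qquad
h^{-2}\big(M(Q+hw^\epsilon)-M_Q\big)\to\mu\in\R,$$
and let $\T^\epsilon$ be its blow-up time. Let $Z$ solve \eqref{elim} with
$q(0)=0$, $\ell(0)=1$ and
$$\dot q(0)=-\frac4{M_Q}(w_2,\nabla Q),\qquad
\dot\ell(0)=-\frac4\kappa(w_2,\Lambda Q),\qquad m(0)=\mu-N(w).$$
Then the following holds as $\epsilon\to0$.
\begin{itemize}
\item[(i)] $\epsilon^{1/3}\T^\epsilon\to\tau_*$ in probability in $[0,\infty]$.
\item[(ii)] For every random time $\tau_1<\tau_*$,
$$\sup_{\tau\le\tau_1}\inf_\gamma\Big\|u^\epsilon(\tau/h)-
\frac{e^{i\gamma}}{\ell(\tau)^{d/2}}Q\Big(\frac{\cdot-q(\tau)}{\ell(\tau)}\Big)
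\Big\|_{\xH^1}\to0\quad\text{in probability.}$$
\item[(iii)] On $\{\tau_*<\infty\}$, outside an event whose probability tends to
$0$, the solution collapses at a point $x^\epsilon$. This means that for $t$
near $\T^\epsilon$ there is $g(t)=(X(t),\lambda(t),\gamma(t))$ with
$\|g(t)^{-1}u^\epsilon(t)-Q\|_{\xH^1}\le Ch$, $\lambda(t)\to0$ and
$X(t)\to x^\epsilon$. Moreover $x^\epsilon\to q(\tau_*)$ in probability on
$\{\tau_*<\infty\}$.
\end{itemize}
\end{thrm}

\begin{rmrk}
On $\{\tau_*=\infty\}$ the theorem gives $\epsilon^{1/3}\T^\epsilon\to\infty$.
It does not say that the solution is global, and we make no claim about times
much longer than $\epsilon^{-1/3}$.
\end{rmrk}

\section{The main tools}\label{s3}
The constants $c$ and $C$, and those implied by $\lesssim$ and $O(\cdot)$, are
independent of $\epsilon$.

\subsection{The radiated mass and the absence of internal modes}
\begin{lmm}\label{l1}
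We have $N(w)=(\sN w,w)$, where $\sN=I+K$ is a bounded symmetric nonnegative
operator on $\xL^2$ with kernel $\G$, and $(\sN w,\A w)=0$ for $w\in\xH^2$. The
operator $K$ is compact and $g\mapsto gKg^{-1}$ is $C^\infty$ for the operator
norm. In particular the commutators of $K$ with $\Lambda$, $\p_j$ and $i$ are
compact.
\end{lmm}
\begin{proof}
The dimension of $\G$ is even, so there is a linear map $J$ of $\G$ with
$J^2=-I$. Let $\A_0=-i(1-\Delta)$ and
$$\tilde\A=\A P+J(I-P)=\A_0+{\mathcal V}.$$
Here ${\mathcal V}$ is the sum of the multiplication by a Schwartz matrix and of
a finite rank operator with Schwartz kernel. For real $r$ the operator
$\tilde\A-r:\xH^2\to\xL^2$ is Fredholm of index zero. It is injective on $\G$.
It is also injective on $P\xH^2$, since $\A\zeta=r\zeta$ gives
$(L\zeta,\zeta)=r(i\zeta,\zeta)=0$. Hence it has an inverse $R(r)$, and in
particular $|\A|^{-1}$ is bounded. Let $R_0(r)=(\A_0-r)^{-1}$. A Neumann series
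for large $|r|$ gives, for $R$ as for $R_0$,
\begin{equation}\label{eres}
\|R(r)\|_{\xL^2\to\xL^2}\lesssim\langle r\rangle^{-1},\qquad
\|R(r)\|_{\xL^2\to\xH^2}\lesssim1.
\end{equation}

Since $L=i\A$, we have $\sN=i\A|\A|^{-1}P$. Symmetry, positivity, the kernel and
the identity $(\sN w,\A w)=0$ follow from the spectral theorem on $P\xH^1$ and
density. The spectral theorem also shows that
$-\frac1\pi{\rm p.v.}\int_\R R(r)dr$ equals $\A|\A|^{-1}P+J(I-P)$. The same
integral for $R_0$ equals $-i$. Therefore
$$K=\frac i\pi\int_\R R(r){\mathcal V}R_0(r)\,dr-iJ(I-P),$$
and the integral is a norm convergent integral of compact operators.

Conjugation by $g$ turns $\A_0$ into $-i(1-\lambda^2\Delta)$, which is smooth in
$g$ as an operator from $\xH^2$ to $\xL^2$. The conjugates of ${\mathcal V}$ and
$J(I-P)$ are smooth in $g$ as operators on $\xL^2$. By the resolvent identity,
all the derivatives in $g$ of the conjugated resolvents satisfy \eqref{eres},
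locally uniformly in $g$. We may thus differentiate under the integral. The
commutators are derivatives at the identity, hence norm limits of compact
operators.
\end{proof}

Let ${\mathcal F}$ be the family of the $2d+3$ functions $|y|^2Q$, $y_jQ$,
$i\Lambda Q$, $i\Lambda^2Q$, $i\p_jQ$. As in \cite{MR2} we set
$$\tilde H(\eta)=H(\eta)-\frac{(\eta_1,L_+\Lambda^2Q)(\eta_1,\Lambda Q)}{\|\Lambda Q\|^2}.$$

\begin{lmm}\label{l2}
For $\eta\in\xH^1$, with $S=\sum_{\phi\in{\mathcal F}\cup\{Q\}}(\eta,\phi)^2$,
$$(L\eta,\eta)\geq c\|\eta\|_{\xH^1}^2-CS,\qquad \tilde H(\eta)\geq c|\eta|_1^2-CS.$$
\end{lmm}
\begin{proof}
Subtracting from $\eta$ a Schwartz function of size $O(S^{1/2})$, we may assume
that $S=0$. The first inequality then follows from Section \ref{s22}, because
$(Q,\Lambda^2Q)=-\|\Lambda Q\|^2\neq0$. For the second, write
$\eta=\eta'+a\Lambda Q$ with $(\eta',\Lambda Q)=0$, so that (S) applies to
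$\eta'$. By \eqref{ealg},
$$[L_+,\Lambda]\Lambda Q=L_+\Lambda^2Q+2\Lambda Q,\qquad
(\Lambda Q,L_+\Lambda^2Q)=2\|\Lambda Q\|^2.$$
Thus $H(\eta)=H(\eta')+a(\eta_1,L_+\Lambda^2Q)$, that is
$\tilde H(\eta)=H(\eta')\geq c|\eta'|_1^2$. Finally
$(\Lambda Q,|y|^2Q)=-\kappa$, so $\kappa|a|=|(\eta',|y|^2Q)|\lesssim|\eta'|_1$.
\end{proof}

\begin{lmm}\label{l3}
For every Schwartz function $\phi$,
$$\lim_{S\to\infty}\ \sup_{\|\eta\|_{\xH^1}\le1}\ \frac1S\int_0^S(e^{s\A}P\eta,\phi)^2ds=0.$$
\end{lmm}
\begin{proof}
By the RAGE theorem \cite[Theorem XI.115]{RS} it suffices to show that the
complexification of $\A$ on $P\xH^1$ has no eigenvalue. An eigenvalue gives a
nonzero smooth periodic solution $\zeta(s)\in P\xH^1$. Choose $a(s)$ such that
$\eta=\zeta+iaQ$ is orthogonal to $i\Lambda^2Q$. Then $\eta$ is periodic and
orthogonal to ${\mathcal F}\cup\{Q\}$, and $\p_s\eta=\A\eta+ia'Q$. Pairing with
$i\Lambda^2Q$ gives $a'\|\Lambda Q\|^2=-(\eta_1,L_+\Lambda^2Q)$.

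Let $\chi\in C_c^\infty$ equal $1$ near $0$, let $v_R=y\chi(y/R)$ and
$\Lambda_R=v_R\cdot\nabla+\frac12{\rm div}\,v_R$. Then
$$\frac12\frac d{ds}(i\eta,\Lambda_R\eta)=(L\eta-a'Q,\Lambda_R\eta).$$
We integrate over a period, integrate by parts in $y$ and let $R\to\infty$. By
dominated convergence $\int\tilde H(\eta)ds=0$. Lemma \ref{l2} gives $\eta=0$,
and so $\zeta=P\eta=0$.
\end{proof}

\subsection{Modulation and the local virial inequality}
Let $\vartheta=-b|y|^2/4+\nu\cdot y$ and $Q_{b,\nu}=e^{i\vartheta}Q$. We
decompose a function $u$ close to the orbit of $Q$ as
\begin{equation}\label{edec}
u=g(Q_{b,\nu}+\eta),\qquad z:=e^{-i\vartheta}\eta\ \text{ orthogonal to }{\mathcal F}.
\end{equation}
The derivatives of $z$ with respect to $\lambda,X,\gamma,b,\nu$ at $u=Q$ are
$\Lambda Q$, $\nabla Q$, $-iQ$, $i|y|^2Q/4$, $-iyQ$. Their matrix against
${\mathcal F}$ is invertible, by parity and because
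$$(\Lambda Q,|y|^2Q)=-\kappa,\quad(\p_jQ,y_jQ)=-\tfrac12M_Q,\quad
(Q,\Lambda Q)=0,\quad(Q,\Lambda^2Q)\neq0.$$
The implicit function theorem thus defines the parameters as smooth equivariant
functions of $u$ on an $\xL^2$ neighborhood of the orbit. The conditions involve
only pairings with Schwartz functions. Hence, near $Q$, the parameters have
bounded derivatives up to order three even for the weaker norm
$\|\langle y\rangle^{-2}u\|$. We set
$$\alpha=|b|+|\nu|+\|\eta\|_{\xH^1},\qquad\Theta=b^2+|\nu|^2+|\eta|_1^2,\qquad Y=b/\lambda,$$
and we let $\U$ be the set where $\alpha<\alpha_0$, with $\alpha_0$ small.

For a smooth function $F$ of $u\in\xL^2$, let
$\D F(u)=dF(u)\cdot i(\Delta u+f(u))$ be its derivative along the deterministic
flow, and write $F_s=\lambda^2\D F$. Define
\begin{gather*}
a_1=\frac{\lambda_s}\lambda+b,\qquad a_2=\frac{X_s}\lambda-2\nu,\qquad a_3=b_s+b^2-2ba_1,\\
a_4=\nu_s+b\nu-a_1\nu+\tfrac12ba_2,\qquad a_5=\gamma_s-1-|\nu|^2-a_2\cdot\nu,
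\end{gather*}
so that
\begin{equation}\label{eY}
\lambda^3\D Y=a_3+ba_1,\qquad\lambda^3\D(\nu/\lambda)=a_4-\tfrac12ba_2.
\end{equation}
Substituting \eqref{edec} in the deterministic equation gives
\begin{equation}\label{ez}
\begin{gathered}
z_s=\A z+iF_2(z)+{\mathcal M}(Q+z),\\
{\mathcal M}=a_1\Lambda+a_2\cdot\nabla+i\left(\tfrac14a_3|y|^2-a_4\cdot y-a_5\right),
\end{gathered}
\end{equation}
where $F_2(z)=f(Q+z)-f(Q)-f'(Q)z$. These computations are made for Schwartz $u$.
Pairing \eqref{ez} with ${\mathcal F}$ gives a linear system for the $a_j$ whose
coefficients are continuous on $\xH^1$. The $a_j$ therefore extend continuously
to $\U$.

\begin{prpstn}\label{p1}
On $\U$ we have
\begin{gather}
|a_5|\lesssim|\eta|_0,\qquad
|a_1|+|a_2|+|a_4|+\left|\tfrac\kappa4a_3-2(z,Q)\right|\lesssim|\eta|_0|\eta|_1,\label{emod}\\
2(z,Q)=M-M_Q-\|\eta\|^2,\qquad\|j\|_{\xL^1}^2\lesssim\lambda^{-2}\Theta,\label{emass}\\
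\alpha^2\lesssim|M-M_Q|+\lambda^2E_+,\label{eapr}\\
\lambda^3\D Y\geq c\,\Theta-C\lambda^2E_+.\label{evir}
\end{gather}
\end{prpstn}
\begin{proof}
{\bf The modulation equations.} For $\phi\in{\mathcal F}$, the Sobolev
inequality gives $|(F_2(z),\phi)|\lesssim|\eta|_0|\eta|_1$, and
$|({\mathcal M}z,\phi)|\lesssim|\eta|_0\sum|a_j|$. Also
$(\A z,\phi)=O(|\eta|_0)$, so that $\sum|a_j|\lesssim|\eta|_0$. By \eqref{ealg}
and \eqref{edec}, $(\A z,\phi)$ vanishes for $\phi=|y|^2Q$, $y_jQ$, $i\p_jQ$ and
equals $2(z,Q)$ for $\phi=i\Lambda Q$. In these four cases
$({\mathcal M}Q,\phi)$ involves only $a_1$, $a_2$, $a_4$, $a_3$ respectively.
This proves \eqref{emod}.

Let $r=|(z,Q)|$ and let ${\mathcal R}$ denote any term
$O(\alpha|\eta|_1^2+\alpha r)$. Pairing with $i\Lambda Q$ and $i\Lambda^2Q$ gives
more precisely
\begin{align*}
\tfrac\kappa4a_3&=2(z,Q)+(F_2(z),\Lambda Q)-a_5(z,\Lambda Q)+{\mathcal R},\\
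a_5\|\Lambda Q\|^2&=(z_1,L_+\Lambda^2Q)+O(r+|\eta|_1^2).
\end{align*}
Since $|z-\eta|\lesssim\alpha\langle y\rangle^2|\eta|$, we may replace $z$ by
$\eta$ in the localized quadratic terms at the cost of an error ${\mathcal R}$.
Let $I=\int(V_+\eta_1^2+V_-\eta_2^2)$. Expanding $f$ to second order, we find
$(F_2(z),\Lambda Q)=I+H(\eta)-\|\nabla\eta\|^2+{\mathcal R}$. Hence
\begin{equation}\label{ea3}
\tfrac\kappa4a_3=2(z,Q)+I-\|\nabla\eta\|^2+\tilde H(\eta)+{\mathcal R}.
\end{equation}

{\bf Mass, current and energy.} Both statements in \eqref{emass} follow by
expanding $g^{-1}u=Q_{b,\nu}+\eta$. For the energy we use $E(Q)=0$, the
inequality $\int|\eta|^{2+4/d}\lesssim\|\eta\|^{4/d}\|\nabla\eta\|^2$, and
$$-\Delta Q_{b,\nu}-f(Q_{b,\nu})=e^{i\vartheta}\left(-Q+ib\Lambda Q
-2i\nu\cdot\nabla Q+|\nabla\vartheta|^2Q\right).$$
By \eqref{edec}, the pairing of the right side with $\eta$ is
$(|\nu|^2-1)(z,Q)$. Thus
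\begin{equation}\label{een}
2\lambda^2E=\tfrac\kappa4b^2+M_Q|\nu|^2-2(z,Q)+\|\nabla\eta\|^2-I+{\mathcal R}.
\end{equation}
Adding the mass identity gives
$$2\lambda^2E+M-M_Q=\tfrac\kappa4b^2+M_Q|\nu|^2+(L\eta,\eta)+{\mathcal R}.$$
The quantity $S$ of Lemma \ref{l2} is $O(r^2+\alpha^2|\eta|_0^2)$, so it is of
type ${\mathcal R}$. Since $r\le|M-M_Q|+\alpha^2$, we obtain \eqref{eapr}.

{\bf The virial inequality.} Adding \eqref{ea3} and \eqref{een},
$$\tfrac\kappa4a_3=\tfrac\kappa4b^2+M_Q|\nu|^2+\tilde H(\eta)-2\lambda^2E+{\mathcal R}.$$
By \eqref{een}, $r\lesssim\Theta+\lambda^2|E|$, so
${\mathcal R}=O(\alpha\Theta+\alpha\lambda^2|E|)$. Also $ba_1=O(\alpha\Theta)$.
Lemma \ref{l2} and \eqref{eY} give \eqref{evir} if $\alpha_0$ is small.
\end{proof}

\subsection{The It\^o formula and an energy estimate}
Let $F$ be smooth on an open subset of $\xL^2$, and suppose that $\D F$ extends
continuously to $\xH^1$. Let $\p_kF(u)$ and $\p_k^2F(u)$ be the first two
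derivatives at $r=0$ of $F(e^{-ire_k}u)$, and let $\cL=\frac12\sum_k\p_k^2$.
While the solution stays in the open set,
\begin{equation}\label{eito}
dF=(\D F+\epsilon\cL F)\,dt+\sqrt\epsilon\sum_k\p_kF\,d\beta_k.
\end{equation}
To see this, apply the It\^o formula to $F(\Pi_nu)$, where $\Pi_n$ is a Fourier
cutoff. The deterministic part of the drift differs from $\D F(\Pi_nu)$ by a
term controlled by $\|\Pi_nf(u)-f(\Pi_nu)\|$. This tends to $0$ uniformly on the
compact subsets of $\xH^1$.

\begin{lmm}\label{l4}
Let $F$ be one of $X$, $\lambda$, $Y$, $\nu/\lambda$. On
$\U\cap\{\lambda\le n\}$ we have $\sum_k|\p_kF|^2+|\cL F|\le C_n$. Moreover, with
errors $O(\alpha)$ in $l^2$,
$$\p_kY=\frac2\kappa\p_\ell U_k(X,\lambda)+O(\alpha),\qquad
\p_k\frac\nu\lambda=-\frac1{M_Q}\nabla_qU_k(X,\lambda)+O(\alpha).$$
\end{lmm}
\begin{proof}
By equivariance we compute at $g^{-1}u=Q+O(\alpha)$. This costs a factor
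$\lambda$ for $X$ and $\lambda$, and a factor $\lambda^{-1}$ for $Y$ and
$\nu/\lambda$. As $F$ does not depend on the phase, $e_k$ may be replaced by
$\theta_k(y)=e_k(X+\lambda y)-e_k(X)$, and
$\sum_k\theta_k^2\lesssim\lambda^2|y|^2$. The bounds follow from the bounds on
the derivatives of the parameters for the norm $\|\langle y\rangle^{-2}u\|$.
Finally, pairing with $i\Lambda Q$ and $i\nabla Q$ shows that at $Q$
\begin{equation}\label{edb}
db(Q)\cdot v=\frac4\kappa(v_2,\Lambda Q),\qquad d\nu(Q)\cdot v=-\frac2{M_Q}(v_2,\nabla Q).
\end{equation}
We take $v=-i\theta_kQ$ and integrate by parts.
\end{proof}

\begin{lmm}\label{l5}
Let $u^\epsilon$ be as in Theorem \ref{t1} and let $T,r>0$. Outside an event of
probability $e^{-2r}$, for every $\tau\le T$ such that $u^\epsilon$ stays in
$\U$ on $[0,\tau/h]$,
$$h^{-2}E_+(u^\epsilon(\tau/h))\le C_T\Big(1+r+\int_0^\tau\lambda(u^\epsilon(\tau'/h))^{-2}d\tau'\Big).$$
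\end{lmm}
\begin{proof}
The function $Q$ is a critical point of $E+M/2$, so $E(u^\epsilon(0))=O(h^2)$.
By \eqref{eE} and \eqref{escal}, $h^{-2}E$ has a bounded drift in the time
$\tau$. By \eqref{emass} and \eqref{eapr}, the derivative of its bracket is at
most $Ch^{-2}\|j\|_{\xL^1}^2\le C(\lambda^{-2}+h^{-2}E_+)$. We conclude with
\eqref{emart} for $a=1$ and the Gronwall lemma.
\end{proof}

\subsection{The limit system at its lifetime}
Let $\Sigma(q,\ell)$ be the diffusion matrix of $(\dot q,\dot\ell)$ in
\eqref{elim}. It is bounded by (A). We have $U_k=\int e_k|gQ|^2$ and
$\Gamma=\sum_k(g\sN g^{-1}(ie_k\,gQ),ie_k\,gQ)$ with $g=(q,\ell,0)$. Hence
$\Sigma$ and $\Gamma$ are smooth, by Lemma \ref{l1}. The derivatives of $|gQ|^2$
in $q$ and $\ell$ are linearly independent, so $\Sigma$ is positive definite by
(B). Moreover
\begin{equation}\label{eG}
0<\Gamma(q,\ell)\le C\min(1,\ell^2).
\end{equation}
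For the upper bound we use $\sN(iQ)=0$ to subtract $e_k(q)$ from $e_k$. If
$\Gamma$ vanished, each $ie_k(q+\ell\,\cdot)Q$ would lie in $\G$. Each $e_k$
would then be a bounded polynomial, hence a constant, which contradicts (B).

\begin{prpstn}\label{p2}
For every initial condition, almost surely on $\{\tau_*<\infty\}$, as
$\tau\to\tau_*$, $q$ has a limit, $m$ has a positive limit, $\ell\to0$,
$\dot\ell\to-\infty$, and
\begin{equation}\label{eint}
\sup_{\tau<\tau_*}\frac1{1+|\dot\ell(\tau)|}\int_0^\tau\ell^{-2}d\tau'<\infty.
\end{equation}
\end{prpstn}
\begin{proof}
On $\{\tau_*<\infty\}$ the processes $q$, $\dot q$, $m$ and the martingale part
of $\dot\ell$ have finite limits at $\tau_*$. Let $m_*$ be the limit of $m$.

{\bf Step 1: $m_*$ is not negative.} The process
$\dot\ell^2-4m/(\kappa\ell^2)$ has drift
$\Sigma_{\ell\ell}+4\Gamma/(\kappa\ell^2)$, which is bounded by \eqref{eG}. Once
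$m<0$ this process is nonnegative. Up to a term linear in time it is then a
nonnegative local supermartingale, so it is bounded on bounded intervals. Thus
$\dot\ell$ and $1/\ell$ remain bounded, and $\tau_*=\infty$.

{\bf Step 2: the case $m_*\geq0$.} Now $m>0$ on $[0,\tau_*)$, and $\dot\ell$ is
the sum of a convergent process and of $-\frac4\kappa\int_0^\tau m\ell^{-3}$. So
either $\dot\ell$ is bounded or it tends to $-\infty$. In both cases $\ell$ has
a finite limit. This limit is $0$, since otherwise $Z$ would remain in a compact
subset of $\{\ell>0\}$.

Suppose that $m_*>0$. If $\dot\ell$ were bounded we would have
$\ell\lesssim\tau_*-\tau$ and $\int m\ell^{-3}=\infty$, a contradiction. Thus
$\dot\ell\to-\infty$, and \eqref{eint} follows from
$\ell^{-2}\lesssim m\ell^{-3}$. The constants in this step are random.

Suppose that $m_*=0$. If $\dot\ell\to-\infty$, then near $\tau_*$ the width
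decreases and $\ell\geq\tau_*-\tau$. Hence
$m=\int_\tau^{\tau_*}\Gamma\lesssim\ell^3$ and the drift of $\dot\ell$ is
bounded, a contradiction. So $Z$ is bounded, $\ell\lesssim\tau_*-\tau$ and
$m\lesssim(\tau_*-\tau)^3$. In particular
\begin{equation}\label{ediv}
\int_0^{\tau_*}|m|^{-1/2}d\tau=\infty.
\end{equation}

{\bf Step 3: $m_*\neq0$ for almost every initial condition.} Let $\pi(Z_0)$ be
the probability of $\{\tau_*<\infty,\ m_*=0\}$ starting from $Z_0$. We may write
\eqref{elim} with $d+1$ Brownian motions and the smooth matrix $\Sigma^{1/2}$.
The It\^o and Stratonovich forms coincide, and all the vector fields are
divergence free. The local stochastic flow is therefore injective and preserves
the Lebesgue measure \cite{Ku}. With $\psi=|m|^{-1/2}{\bf 1}_{|Z|\le n}$ we get
$$\int\E_{Z_0}\Big[\int_0^{n\wedge\tau_*}\psi(Z)\,d\tau\Big]dZ_0\le n\int\psi<\infty.$$
Since $n$ is arbitrary, \eqref{ediv} gives $\pi=0$ almost everywhere.

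{\bf Step 4: $m_*\neq0$ for every initial condition.} The noise vector fields
span the directions $\dot q$ and $\dot\ell$. Their brackets with the drift add
the directions $q$ and $\ell$. On the open set $O=\{\nabla\Gamma\neq0\}$ one
more bracket adds the direction $m$. The law of the process killed at $\tau_*$
solves the Fokker--Planck equation. By H\"ormander's theorem \cite{Ho}, its
restriction to $O$ has a density at each positive time. On $\{\tau_*<\infty\}$
the $C^1$ function $\tau\mapsto\Gamma(q,\ell)$ is positive and tends to $0$, so
$Z(\tau)\in O$ for some rational $\tau\in(0,\tau_*)$. The Markov property and
Step 3 give
$$\pi(Z_0)\le\sum_{\tau\in{\mathbb Q},\,\tau>0}
\E_{Z_0}\big[\pi(Z(\tau));\ \tau<\tau_*,\ Z(\tau)\in O\big]=0.\qedhere$$
\end{proof}

\section{Proof of the limit theorem}\label{s4}
In this section $X,\lambda,b,\nu,\eta,\dots$ are evaluated at $u^\epsilon(t)$.

\subsection{Convergence before the collapse}
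As long as $u^\epsilon$ stays in $\U$ we set, at $t=\tau/h$,
$$Z^\epsilon(\tau)=\Big(X,\ \lambda,\ \frac{2\nu}{h\lambda},\ -\frac Yh,\ m^\epsilon\Big),
\qquad m^\epsilon=\frac{M-M_Q-N(\eta)}{h^2}.$$

\begin{prpstn}\label{p3}
Let $\tau_1<\tau_*$ be a random time. With a probability tending to one,
$\T^\epsilon>\tau_1/h$ and $u^\epsilon$ stays in $\U$ on $[0,\tau_1/h]$.
Moreover $\sup_{\tau\le\tau_1}(|Z^\epsilon-Z|+\alpha)\to0$ in probability.
\end{prpstn}
\begin{proof}
Fix $T$, $n$ and $R$ large. Let $\sigma$ be the first slow time at which
$\tau=T$, or $|X|\geq n$, or $\lambda\notin(1/n,n)$, or $\alpha\geq Rh$. For
small $h$ the solution stays in $\U$ and is bounded in $\xH^1$ up to $\sigma/h$,
so $\sigma/h<\T^\epsilon$. In Steps 1 to 3 we work before $\sigma$, and the
constants may depend on $T$, $n$, $R$. By Proposition \ref{p1}, $a_5=O(h)$,
while $(z,Q)$ and $a_1,\dots,a_4$ are $O(h^2)$.

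{\bf Step 1: local decay of the radiation.} We show that for every compact
operator $K'$ from $\xH^1$ into $\xL^2$,
\begin{equation}\label{edecay}
\E\int_0^\sigma\|K'\eta/h\|^2d\tau\to0.
\end{equation}
Up to $O(h^2)$, $\eta$ is orthogonal to $Q$ and to ${\mathcal F}$. The only
direction of $\G$ orthogonal to $Q$, $|y|^2Q$, $y_jQ$, $i\Lambda Q$, $i\p_jQ$ is
$iQ$. Hence $\eta=P\eta+iaQ+O(h^2)$ in $\xH^1$, and pairing with $i\Lambda^2Q$
gives $|a|\lesssim|(P\eta,i\Lambda^2Q)|+h^2$. As $\eta/h$ is bounded in $\xH^1$,
finite rank approximation reduces \eqref{edecay} to
\begin{equation}\label{edecay2}
\E\int_0^\sigma(P\eta/h,\phi)^2d\tau\to0\quad\text{for each Schwartz function }\phi.
\end{equation}

Let $\phi_s=(e^{s\A}P)^*\phi$. This is a smooth curve in the Schwartz space, and
$(iQ,\phi_s)=0$. Fix $S$, let $t_0$ be a multiple of $S$, let
$t\in[t_0,t_0+S]$, and put $\lambda_0=\lambda(t_0)$. We apply \eqref{eito} to
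$$t'\mapsto\big(z(t'),\phi_{(t-t')/\lambda_0^2}\big),\qquad t_0\le t'\le t\wedge(\sigma/h).$$
In \eqref{ez} the term $a_5Q$ does not contribute. The drift is therefore
$O(h^2+h|\lambda-\lambda_0|)$, and the derivative of the bracket is
$O(\epsilon)$. By \eqref{emod} and Lemma \ref{l4}, $\lambda-\lambda_0$ is $O(h)$
in mean square. Also $(z-\eta,\phi_s)=O(h^2)$. We obtain
$$\E\Big[\big(P\eta(t)-e^{(t-t_0)\A/\lambda_0^2}P\eta(t_0),\phi\big)^2;\ t<\sigma/h\Big]\le C_Sh^3.$$
We integrate in $t$, use Lemma \ref{l3} and sum over $t_0$. The expectation in
\eqref{edecay2} is then at most $(T+hS)(C_Sh+\varpi(S))$, where $\varpi(S)$ does
not depend on $h$ and tends to $0$ as $S\to\infty$. This proves
\eqref{edecay2}.

We call \emph{negligible} a process bounded by $Ch$ plus a finite sum of terms
$\|K'\eta/h\|$ with fixed compact $K'$. For example $|\eta|_0/h$,
$\|K\eta\|/h$ and $\|\langle y\rangle^{-1}\sN\eta\|/h$ are negligible. By
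\eqref{edecay}, the integrals of negligible processes against $d\tau$, or
against the $dB_k$ when their $l^2$ norm is negligible, tend to $0$ in
probability uniformly on $[0,\sigma]$.

{\bf Step 2: the radiated mass.} Let $\cN(u)=N(\eta)$. We have
$$\cN(u)=\big(g\sN g^{-1}(u-gQ_{b,\nu}),\,u-gQ_{b,\nu}\big),$$
so $\cN$ is a smooth invariant function of $u\in\xL^2$ by Lemma \ref{l1}. Along
the deterministic flow,
$$\eta_s=i\big(\Delta\eta-\eta+f(Q_{b,\nu}+\eta)-f(Q_{b,\nu})\big)
+{\mathcal B}\eta+e^{i\vartheta}{\mathcal M}Q,$$
where ${\mathcal B}=\frac{\lambda_s}\lambda\Lambda+\frac{X_s}\lambda\cdot\nabla-i(\gamma_s-1)$
is antisymmetric and has coefficients $O(h)$. We rewrite this as
$$\eta_s=\A\eta-ia_5Q+{\mathcal B}\eta+if(\eta)+R_1.$$
Each term of $R_1$ contains $Q$ or one of its derivatives as a factor, and
$\|\langle y\rangle R_1\|\lesssim h^2$ by the Sobolev inequality. Also
$\|f(\eta)\|\lesssim h^3$. By Lemma \ref{l1} the first two terms do not
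contribute to $\D\cN$, so that
$$\lambda^2\D\cN=([K,{\mathcal B}]\eta,\eta)+2(\sN\eta,if(\eta)+R_1).$$
The right side is continuous on $\xH^1$, so \eqref{eito} applies. By the
compactness of the commutators, $h^{-3}\D\cN$ is negligible.

We turn to the noise terms. For fixed $v$, the remainder $\eta$ of $Q+rv$ equals
$rv$ modulo $\G$, up to $o(r)$ in $\xL^2$. Hence $\cN(Q)=0$, $d\cN(Q)=0$ and
$d^2\cN(Q)=2\sN$. Moreover $\sN(Q_{b,\nu}-Q)=O(h^2)$. With
$\theta_k=e_k(X+\lambda\,\cdot)$, Taylor's formula at $Q$ gives
$$\cL\cN=\sum_kN(i\theta_kQ)+O(h)=\Gamma(X,\lambda)+O(h),\qquad
\p_k\cN=-2(\sN\eta,i\theta_kQ)+O(h^2),$$
the last error being measured in $l^2$. By (A), the $l^2$ norm of
$(\p_k\cN/h)_k$ is negligible. By \eqref{eito} and \eqref{escal},
$$dm^\epsilon=-\big(h^{-3}\D\cN+\cL\cN\big)d\tau-h^{-1}\sum_k\p_k\cN\,dB_k.$$
This is the last equation of \eqref{elim}, up to negligible coefficients.

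{\bf Step 3: the center and the width.} By \eqref{emod}, $h^{-1}\D X$ and
$h^{-1}\D\lambda$ equal $2\nu/(h\lambda)$ and $-Y/h$ up to $O(h)$. By
\eqref{eY} and \eqref{emod}, $h^{-2}\D(\nu/\lambda)$ is negligible. By
\eqref{emass}, $2(z,Q)=h^2m^\epsilon+(K\eta,\eta)$. So \eqref{eY} and
\eqref{emod} show that
$$h^{-2}\D Y-\frac{4m^\epsilon}{\kappa\lambda^3}\quad\text{is negligible.}$$
The noise terms are given by Lemma \ref{l4} and \eqref{escal}. Thus $Z^\epsilon$
satisfies the integral form of \eqref{elim} on $[0,\sigma]$, with an error that
tends to $0$ uniformly in probability.

{\bf Step 4: conclusion.} By \eqref{edb} and $d^2\cN(Q)=2\sN$, we have
$Z^\epsilon(0)\to Z(0)$. Before $\sigma$ the process $Z^\epsilon$ stays in a
fixed compact subset of $\{\ell>0\}$, and the coefficients of \eqref{elim} are
locally Lipschitz. The Gronwall lemma shows that $Z^\epsilon-Z\to0$ uniformly in
probability, up to $\sigma$ and to the exit time of $Z$ from any compact subset
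of $\{\ell>0\}$.

Given $r>0$, choose $T$ and $n$ such that, with probability at least
$1-e^{-r}$, $\tau_1<T$ and on $[0,\tau_1]$ we have $|Z|\le n/2$ and
$\ell\geq2/n$. By Lemma \ref{l5} and \eqref{eapr} we can choose $R$ such that,
with probability at least $1-e^{-2r}$, $\alpha\le Rh/2$ on $[0,\sigma]$. Then
$\limsup_{\epsilon\to0}\PP(\sigma\le\tau_1)\le2e^{-r}$, and $r$ is arbitrary.
\end{proof}

\subsection{A blow-up criterion}
By \eqref{eapr} and \eqref{evir} there is $\theta>0$ such that, on $\U$, the
conditions $Y>0$ and $E\le\theta Y^2$ imply
\begin{equation}\label{egood}
\alpha\lesssim h,\qquad\D Y\geq c\lambda^{-3}\Theta,\qquad\lambda=b/Y\lesssim h/Y.
\end{equation}
Indeed they give $\lambda^2E_+\le\theta b^2$, and $M-M_Q=O(h^2)$.

\begin{prpstn}\label{p4}
Let $p$ be large and let $h\le h_0(p)$. Let $t_0<\T^\epsilon$ be a stopping time
at which $u^\epsilon\in\U$, $Y=Y_0\geq ph$ and $E\le\frac12\theta Y_0^2$. Then,
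with conditional probability at least $1-C/p$,
$$\T^\epsilon\le t_0+\frac C{p^2h},$$
and the solution collapses at a point $x^\epsilon$ with
$|x^\epsilon-X(t_0)|\le C/p$. The constant $C$ does not depend on $p$.
\end{prpstn}
\begin{proof}
Let $t_1$ be the minimum of $\T^\epsilon$, of $t_0+1/h$, and of the first time
after $t_0$ at which $\alpha\geq\alpha_0$, or $Y\le Y_0/2$, or
$E\geq\theta Y^2$. On $[t_0,t_1)$ the bounds \eqref{egood} hold, and
$\lambda\le C/p\le1$. Set $A(t)=\int_{t_0}^t\D Y\,dt'$, an increasing process.

{\bf Step 1: the noise terms.} Write $Y=Y_0+A+n_1$, and let $n_2$ be the sum of
the terms containing $\epsilon$ in the It\^o formula for $(X,\lambda)$ started
at $t_0$. By Lemma \ref{l4} and Doob's inequality, $n_1$ and $n_2$ have limits
at $t_1$, and their suprema on $[t_0,t_1)$ have second moments
$O(\epsilon/h)=O(h^2)$. By \eqref{emass} and \eqref{egood}, the martingale part
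$n_3$ of the energy satisfies
$$\langle n_3\rangle\lesssim\epsilon\int_{t_0}^t\lambda^{-2}\Theta\,dt'\lesssim h^3A.$$
We use \eqref{emart} with $a=h^{-2}$ and $r=ph^2$. With conditional probability
at least $1-C/p$ we have, on the whole of $[t_0,t_1)$,
$$|n_1|\le\sqrt p\,h,\qquad|n_2|\le1/p,\qquad n_3\le ChA+ph^2.$$
We work on this event.

{\bf Step 2: blow-up.} Since $Y_0\geq ph$, we have
$Y\geq(1-p^{-1/2})(Y_0+A)$. The drift in \eqref{eE} contributes $O(h^2)$, so
$$E\le\tfrac12\theta Y_0^2+Ch(Y_0+A)\le\Big(\frac\theta2+\frac Cp\Big)(Y_0+A)^2.$$
For large $p$ this gives $E\le\frac34\theta Y^2$ and $Y\geq\frac34Y_0$. Moreover
$\alpha\le\alpha_0/2$ for small $h$. By continuity, none of the three stopping
conditions can be met at $t_1$. Next, $\Theta\geq b^2$ and \eqref{egood} give
$$A'\geq c\,Y^2/\lambda\geq c\,(Y_0+A)^3/h.$$
Therefore $t_1-t_0\le Ch/Y_0^2\le C/(p^2h)<1/h$. The only remaining possibility
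is $t_1=\T^\epsilon$.

{\bf Step 3: the blow-up point.} By \eqref{emod}, the inequality
$\Theta^{1/2}\le\Theta/b$ and \eqref{egood},
$$|\D X|+|\D\lambda|\lesssim\frac{\Theta^{1/2}}\lambda\le\frac{\Theta}{\lambda^2Y}
\lesssim\frac{\lambda A'}Y\lesssim\frac{hA'}{(Y_0+A)^2}.$$
The integral of the right side is at most $h/Y_0\le1/p$. So $X$ and $\lambda$
have limits at $\T^\epsilon$, and $X$ moves by at most $C/p$. The limit of
$\lambda$ is $0$ because the solution is unbounded in $\xH^1$.
\end{proof}

\subsection{End of the proof}
Proposition \ref{p3} gives (ii). It also gives
$\PP(h\T^\epsilon>\tau_1)\to1$ for every random time $\tau_1<\tau_*$, which
proves (i) on $\{\tau_*=\infty\}$.

Fix $T$, and let $\tau_p$ be the first time before $\tau_*$ at which
$\dot\ell\le-2p$, with $\tau_p=\infty$ if there is none. By Proposition
\ref{p2}, $\tau_p\wedge T<\tau_*$ almost surely. On $\{\tau_*\le T\}$ we have
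$\tau_p\to\tau_*$ and $q(\tau_p)\to q(\tau_*)$ as $p\to\infty$, and by
\eqref{eint}
$$\int_0^{\tau_p}\ell^{-2}d\tau\le C_\omega\,p$$
for a finite random variable $C_\omega$.

We apply Proposition \ref{p3} with $\tau_1=\tau_p\wedge T$ and Lemma \ref{l5}
with $r=p$. On $\{\tau_*\le T\}$, outside an event of probability at most
$e^{-2p}+o(1)$ as $\epsilon\to0$, the solution is in $\U$ at the stopping time
$t_0=\tau_p/h$ and satisfies there
$$Y\geq ph,\qquad|X-q(\tau_p)|\le1/p,\qquad E\le C_T(2+p+C_\omega p)h^2.$$
The last bound is at most $\frac12\theta p^2h^2$, except on an event which does
not depend on $\epsilon$ and whose probability tends to $0$ as $p\to\infty$.
Where all these bounds hold, Proposition \ref{p4} applies. Outside a further
event of probability $C/p$, the solution collapses at a point $x^\epsilon$ and
$$0\le h\T^\epsilon-\tau_p\le C/p^2,\qquad|x^\epsilon-q(\tau_p)|\le C/p.$$
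We let $\epsilon\to0$, then $p\to\infty$, then $T\to\infty$. This proves (i) and
(iii). \qed

\begin{rmrk}\label{rdet}
Assumption (B) was used only for Proposition \ref{p2}. When $W=0$ and $m(0)>0$
we have $\ell^2=(1+\dot\ell(0)\tau)^2-4m(0)\tau^2/\kappa$, and the conclusions
of that proposition are immediate. The theorem then holds for the deterministic
equation, where it gives the asymptotics of the blow-up time near $Q$.
\end{rmrk}

\section{Applications to the probability of blow-up}\label{s5}
\subsection{Probability of collapse in the limit system}
\begin{prpstn}\label{p5}
Fix the initial values of $q$, $\ell$, $\dot q$ and $\dot\ell$.
\begin{itemize}
\item[(i)] If $m(0)\le0$, then $\tau_*=\infty$ almost surely.
\item[(ii)] If $m(0)>0$, then $\PP(\tau_*=\infty)>0$, and $\PP(\tau_*<T)>0$ for
every $T>0$.
\item[(iii)] $\PP(\tau_*<\infty)$ tends to $0$ as $m(0)\downarrow0$ and to $1$
as $m(0)\to\infty$.
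\end{itemize}
\end{prpstn}
\begin{proof}
The process $m$ decreases. By Proposition \ref{p2}, $\tau_*=\infty$ as soon as
$m$ reaches $(-\infty,0]$. This gives (i).

Since $\Sigma$ is positive definite, the support theorem \cite{SV} applies to
every smooth path $(q,\ell)$ with $\ell>0$ on a compact interval and with the
prescribed initial position and velocity: $Z$ follows it closely with positive
probability. A path that stays long enough in a compact set makes $m$ negative,
by \eqref{eG}. Hence $\PP(\tau_*=\infty)>0$. For the second claim of (ii) we may
assume that $T\sup\Gamma<m(0)$, so that the drift of $\dot\ell$ is negative up
to time $T$. We choose a path such that, at time $T/2$, $\ell<2$ and $\dot\ell$
is very negative. The martingale part of $\dot\ell$ has a bounded bracket. So,
with conditional probability at least $1/2$, $\ell$ cannot remain positive until
$T$.

For $m(0)\le1$ the coefficients are uniformly bounded, and $\Gamma\geq c$, near
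the initial point. So $m$ is negative at time $2m(0)/c$ with a probability that
tends to $1$ as $m(0)\downarrow0$. For large $m(0)$ we have $m\geq m(0)/2$ on
$[0,1\wedge\tau_*)$. On this interval $\dot\ell$, and then $\ell$, are bounded
from above by a random variable $C_\omega$ which is tight as $m(0)\to\infty$.
Consequently
$$\ell(\tau)\le\ell(0)+C_\omega\tau-c\,m(0)C_\omega^{-3}\tau^2,$$
and $\PP(\tau_*\le1)\to1$.
\end{proof}

\subsection{Noise both hastens and delays the collapse}
Let $\T_d$ be the blow-up time of the deterministic solution issued from
$(1+\delta)Q$. For $\mu>0$, let $Z$ start from $(0,1,0,0,\mu)$ and set
$\Psi(\mu)=\PP(\tau_*<\infty)$. By Proposition \ref{p5},
$$0<\Psi<1,\qquad\Psi(0+)=0,\qquad\Psi(\infty)=1.$$

\begin{prpstn}\label{p6}
Under the assumptions of Theorem \ref{t1} on $d$ and on the noise, take the
initial datum $(1+\delta)Q$ and the intensity $\epsilon=(2M_Q\delta/\mu)^{3/2}$.
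As $\delta\to0$, the ratio $\T^\epsilon/\T_d$ converges in law in $[0,\infty]$
to $2\sqrt{\mu/\kappa}\,\tau_*$. In particular, for every $A>0$,
$$\liminf_{\delta\to0}\PP(\T^\epsilon>A\T_d)\geq1-\Psi(\mu)>0,\qquad
\liminf_{\delta\to0}\PP(\T^\epsilon<\T_d/A)>0.$$
\end{prpstn}
\begin{proof}
Theorem \ref{t1} applies with $w=0$, and Remark \ref{rdet} gives
$h\T_d\to\frac12\sqrt{\kappa/\mu}$. The two inequalities follow from the
portmanteau theorem and Proposition \ref{p5}.
\end{proof}

The intensity at which the noise starts to decide the collapse is thus of order
$\delta^{3/2}$, and $\Psi$ describes the crossover.

\begin{rmrk}
For a homogeneous noise, $\Sigma$ and $\Gamma$ do not depend on $q$. By parity,
the noises driving $\dot q$ and $\dot\ell$ are uncorrelated. The triple
$(\ell,\dot\ell,m)$ is then an autonomous diffusion, and given its path the
limit blow-up point $q(\tau_*)$ is Gaussian. A Gaussian law for the blow-up
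point was conjectured from simulations in \cite{MRRY}. In the present regime the
law is a mixture of Gaussian laws.
\end{rmrk}

\end{document}
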